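\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Blow-up with gauge field and nonlocal term]{Finite time blow-up for the Chern--Simons--Schr\"odinger and Davey--Stewartson equations without symmetry or finite variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the mass critical equation
$$iD_0\phi+(D_1^2+D_2^2)\phi+(\cL|\phi|^2)\phi=0\quad\text{in }\R^2,$$
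where $D_\mu$ is the covariant derivative of a Chern--Simons field and $\cL$ is a Fourier multiplier of order zero. We prove that an $H^1$ solution of mass $M$ and energy $E<0$ cannot exist on an interval longer than $C(M)/|E|$. No symmetry, decay or smallness is assumed. In particular, every negative energy solution of the Chern--Simons--Schr\"odinger system, or of the elliptic--elliptic Davey--Stewartson system, blows up in finite time in both directions. The proof uses only the local conservation of mass and momentum. We correct a truncated variance by a sum of interaction Morawetz potentials and minimize the result over all truncations. The minimum is a bounded and uniformly concave function of time.
\end{abstract}

\maketitle

\section{Introduction}

We consider the collapse of solutions $\phi:I\times\R^2\to\mathbb C$ of the planar Schr\"odinger equation
\begin{equation}\label{eq}
\begin{cases}
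iD_0\phi+(D_1^2+D_2^2)\phi+(\cL\rho)\phi=0,\\
F_{01}=-\kappa j_2,\quad F_{02}=\kappa j_1,\quad F_{12}=-\frac{\kappa}{2}\rho .
\end{cases}
\end{equation}
Here $\kappa\in\R$, $\partial_0=\partial_t$, the potentials $A_0,A_1,A_2$ are real, and
$$D_\mu=\partial_\mu+iA_\mu,\quad F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu,\quad \rho=|\phi|^2,\quad j_k=\im(\bar\phi D_k\phi).$$
The operator $\cL$ is a Fourier multiplier whose symbol $\ell$ is homogeneous of degree zero.

Two models are of this form. For $\kappa=1$ and $\ell\equiv g\in\R$, \eqref{eq} is the \emph{Chern--Simons--Schr\"odinger system} of Jackiw and Pi \cite{JP}, which describes a gas of anyons. For $\kappa=0$, $A_\mu=0$ and $\ell(\xi)=\alpha_1+\alpha_2\xi_1^2/(\xi_1^2+\alpha_3\xi_2^2)$ with $\alpha_3>0$, it is the \emph{elliptic--elliptic Davey--Stewartson system} of water wave theory \cite{DS,GS},
\begin{equation}\label{DS}
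i\partial_t\phi+\Delta\phi+\alpha_1|\phi|^2\phi+\alpha_2\phi\,\partial_1v=0,\qquad \partial_1^2v+\alpha_3\partial_2^2v=\partial_1|\phi|^2 .
\end{equation}
Both conserve the mass $\int\rho\,dx$ and the energy
$$E[\phi]=\int_{\R^2}\big(|D_1\phi|^2+|D_2\phi|^2\big)dx-\frac12\int_{\R^2}\rho\,\cL\rho\,dx .$$
They are mass critical, and solutions with $x\phi\in L^2$ satisfy
\begin{equation}\label{virial}
\frac{d^2}{dt^2}\int_{\R^2}\frac{|x|^2}{2}\rho\,dx=4E[\phi].
\end{equation}
Thus negative energy and finite variance together force blow-up in finite time. Finite variance is not a condition of the energy space, and the data satisfying it have empty interior in $H^1(\R^2)$. The problem treated here is whether negative energy alone suffices.

\subsection{Earlier work on the power nonlinearity}
For the Schr\"odinger equation with a power nonlinearity, the argument based on \eqref{virial} is in Glassey \cite{Gl}. In the mass critical case, Ogawa and Tsutsumi removed the variance condition for radial data \cite{OT1} and in dimension one \cite{OT2}, by truncating the weight $|x|^2$. For general data it was long known only that the solution is unbounded in $H^1$, see Nawa \cite{Na}. Merle and Rapha\"el \cite{MR} obtained finite time blow-up when the mass is slightly above that of the ground state.

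There has been much recent progress. Yang \cite{Ya} and B.~Liu and Yang \cite{LY} treated general data for mass supercritical powers with critical regularity $0<s_c\le\frac12$. They use a virial multiplier that depends on the solution, and they obtain uniform bounds on the lifespan. X.~Liu \cite{XL} settled the mass critical power in all dimensions, and so the case $\kappa=0$, $\ell\equiv1$ of \eqref{eq}. He controls the truncation error by $L^2$ Strichartz estimates in an exterior region of small mass. His bound on the blow-up time depends on the spatial tail of the datum. Almost concavity of truncated variances is also used in \cite{MD}, to describe the mass at the blow-up time.

\subsection{Earlier work on the gauged and nonlocal equations}
For the Chern--Simons--Schr\"odinger system, Berg\'e, de Bouard and Saut \cite{BBS} proved blow-up for negative energy and finite variance. Truncated virial arguments have been used in symmetry classes, see for instance \cite{GG} for radial solutions with supercritical powers. The Cauchy problem is locally well posed in $H^1$ by Lim \cite{Lim}, and for small data in $H^s$, $s>0$, by Liu, Smith and Tataru \cite{LST}. For \eqref{DS}, the local theory and the finite variance criterion are due to Ghidaglia and Saut \cite{GS}. When $\alpha_2\ne0$ this system does not preserve radial symmetry. To our knowledge, the problem for general $H^1$ data has remained open for both models.

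Three difficulties have to be met.
\begin{itemize}
\item[(1)] The right side of \eqref{virial} contains no negative multiple of the kinetic energy. Such a term absorbs the errors in \cite{Ya,LY}.
\item[(2)] For $\kappa\neq0$ the equation contains the long range derivative term $A\cdot\nabla\phi$. The argument of \cite{XL} rests on the small data theory in $L^2$. For the Chern--Simons--Schr\"odinger system without symmetry, that theory is stated as an open problem in \cite{LS}.
\item[(3)] A lifespan bound in terms of mass and energy must allow the mass to split, or to gather far from its initial position.
\end{itemize}

Our argument uses no Strichartz estimate. In a region of small mass, a localized form of the interaction potential $\iint|x-y|\rho(x)\rho(y)$ is convex in time up to errors, with a gain of $\|\rho\|_{\dot H^{1/2}}^2$. This gain is of higher order than the loss $\|\rho\|_2^2$ caused by truncating the variance. We therefore subtract from the truncated variance a sum of such potentials, over a Whitney decomposition of the region where the weight is not quadratic. We then minimize over the positions and sizes of the truncations. At an almost minimizer, the required smallness of the mass holds automatically.

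\begin{remark}
The truncated variance comes from \cite{OT1,OT2}. The interaction Morawetz functional was introduced in \cite{CKSTT}, and its planar form is due to Colliander, Grillakis and Tzirakis \cite{CGT} and to Planchon and Vega \cite{PV}. A truncation that sets in to fifth order, to pay for cutoffs near its edge, appears in \cite{XL}. Weights adapted to the solution appear in \cite{Ya,LY}, with a different construction.
\end{remark}

Section 2 states the results. Section 3 contains the virial inequalities and the choice of weights, and Section 4 completes the proofs. We write $\|\cdot\|_p$ for the $L^p(\R^2)$ norm and $[f]=\||\nabla|^{1/2}f\|_2$. Repeated indices $k,l\in\{1,2\}$ are summed. The positive constants $c,C$ depend at most on $\ell$. In particular they do not depend on the mass or on $\kappa$.

\section{Hypotheses and main results}

We assume throughout:
\begin{itemize}
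\item[(L)] The symbol $\ell$ is real, even, homogeneous of degree zero and smooth on $\R^2\setminus\{0\}$.
\end{itemize}
No sign condition is imposed. We work in the Coulomb gauge,
\begin{equation}\label{Coulomb}
A_1=\frac\kappa2\partial_2\Delta^{-1}\rho,\qquad A_2=-\frac\kappa2\partial_1\Delta^{-1}\rho,\qquad A_0=\kappa\,\partial_1\Delta^{-1}j_2-\kappa\,\partial_2\Delta^{-1}j_1,
\end{equation}
where $\partial_k\Delta^{-1}$ is convolution with $x_k/(2\pi|x|^2)$. A \emph{solution} on an open interval $I$ is a function $\phi\in C(I;H^1(\R^2))$ that satisfies the first equation of \eqref{eq} in distributions, with $A_\mu$ given by \eqref{Coulomb}. The other equations of \eqref{eq} then follow, as the proof of Lemma \ref{lem:cons} shows.

\begin{theorem}\label{thm:main}
Assume {\rm(L)}, and let $\kappa\in\R$, $M\ge1$ and $e>0$. Let $\phi$ be a solution of \eqref{eq} on $I$ with $\|\phi(t)\|_2^2\le M$ and $E[\phi(t)]\le-e$ for all $t\in I$. Then
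\begin{equation}\label{life}
|I|\le\frac{C_*(M)}{e},\qquad\text{where } C_*(M)=\exp\big(CM\log(2+M)\big).
\end{equation}
\end{theorem}

To deduce blow-up we use the local theory in the following form. For the Chern--Simons--Schr\"odinger system \cite{Lim} and for \eqref{DS} \cite{GS}, each $\phi_0\in H^1(\R^2)$ generates a solution that conserves mass and energy, and the time of existence is bounded below in terms of $\|\phi_0\|_{H^1}$. Let $(-T_-,T_+)$ be the maximal interval of this solution.

\begin{corollary}\label{cor}
Consider the Chern--Simons--Schr\"odinger system or the system \eqref{DS}. If $\phi_0\in H^1(\R^2)$ and $E[\phi_0]<0$, then
$$T_-+T_+\le \frac{C_*(\max\{1,\|\phi_0\|_2^2\})}{|E[\phi_0]|},$$
and $\|\nabla\phi(t)\|_2\to\infty$ as $t\uparrow T_+$ and as $t\downarrow-T_-$.
\end{corollary}

Theorem \ref{thm:main} follows from a statement about conservation laws. Let $\rho$ be a function, $j$ a vector field and $T$ a symmetric matrix field on $I\times\R^2$, with the following properties.
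\begin{itemize}
\item[(H1)] $0\le\rho\in C(I;L^1)$, $\|\rho(t)\|_1\le M$, and $j,T\in L^\infty_{\rm loc}(I;L^1)$.
\item[(H2)] For a.e.\ $t$ we have $\sqrt\rho\in H^1$ and $j=\sqrt\rho\,u$ for some $u\in L^2(\R^2;\R^2)$, and
$$T\ge\nabla\sqrt\rho\otimes\nabla\sqrt\rho+u\otimes u\quad\text{a.e.}$$
\item[(H3)] In the sense of distributions,
$$\partial_t\rho+2\dv j=0,\qquad \partial_tj+2\dv T=\tfrac12\nabla\Delta\rho+\rho\nabla\cL\rho .$$
\end{itemize}
We put
$$\theta=\tr T,\qquad E(t)=\int\theta\,dx-\frac12\int\rho\,\cL\rho\,dx.$$

\begin{theorem}\label{thm:hydro}
Assume {\rm(L)} and {\rm(H1)--(H3)} with $M\ge1$. If $E(t)\le-e<0$ for a.e.\ $t\in I$, then \eqref{life} holds.
\end{theorem}

\begin{remark}
The power of $e$ in \eqref{life} is fixed by scaling. The condition $E<0$ cannot be relaxed to $E\le0$, since the static solitons of \cite{JP}, which occur at $g=1$, have zero energy. For $g>1$ the same functions have negative energy. Hence, for every $g>1$, the data that blow up in finite time contain a nonempty open subset of $H^1(\R^2)$.
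\end{remark}

\begin{remark}
Theorem \ref{thm:hydro} requires neither uniqueness nor conservation of energy. Because (H2) is an inequality, it also covers systems with any number of components $\phi_i$ coupled through $\rho=\sum_i|\phi_i|^2$. For these, (H2) is the Cauchy--Schwarz inequality.
\end{remark}

\section{Virial inequalities and the choice of weights}

\begin{lemma}\label{lem:cons}
Let $\phi$ be a solution of \eqref{eq} with $\|\phi(t)\|_2^2\le M$. Then $\rho$, $j$ and $T_{kl}=\re(\overline{D_k\phi}\,D_l\phi)$ satisfy {\rm(H1)--(H3)}, and $E(t)=E[\phi(t)]$.
\end{lemma}

\begin{proof}
Write $A=(A_1,A_2)$ and $p=\im(\bar\phi\nabla\phi)$, so that $j=p+A\rho$. By the Sobolev, Hardy--Littlewood--Sobolev and Calder\'on--Zygmund inequalities, the following hold continuously in time:
$$\rho\in L^q\ (1\le q<\infty),\quad A\in L^4\cap L^\infty,\quad \nabla A\in L^{4/3}\cap L^4,\quad A_0\in L^4,$$
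and $p,j,\nabla\rho,\nabla A_0\in L^{4/3}$. In particular (H1) holds. Where $\phi\neq0$ we have $\bar\phi D_k\phi/|\phi|=\partial_k|\phi|+iu_k$ with $u=j/|\phi|$. On $\{\phi=0\}$ we have $\nabla\phi=0$ a.e., and we set $u=0$ there. This gives (H2), with equality.

The equation reads
$$i\partial_t\phi+\Delta\phi=\cN:=(A_0+|A|^2-\cL\rho)\phi-2iA\cdot\nabla\phi\in C(I;L^2).$$
Mollifying in $x$ and passing to the limit, we get
\begin{align*}
\partial_t\rho+2\dv p&=2\im(\bar\phi\cN),\\
\partial_tp_k+2\partial_l\re(\partial_k\bar\phi\,\partial_l\phi)-\tfrac12\partial_k\Delta\rho&=2\re(\bar\cN\partial_k\phi)-\partial_k\re(\bar\phi\cN).
\end{align*}
Since $\dv A=0$, the first identity is $\partial_t\rho+2\dv j=0$. With \eqref{Coulomb} it gives the three field equations in \eqref{eq}, and hence $\partial_tA\in C(I;L^{4/3})$. Using $\partial_lp_k-\partial_kp_l=2\im(\partial_l\bar\phi\,\partial_k\phi)$, we rewrite the second identity as
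$$\partial_tp_k+2\partial_l\big[\re(\partial_k\bar\phi\,\partial_l\phi)+A_lp_k\big]=\tfrac12\partial_k\Delta\rho+\rho\,\partial_k\cL\rho-\rho\,\partial_kA_0-2j_l\partial_kA_l .$$
The continuity equation also gives
$$\partial_t(A_k\rho)+2\partial_l(A_kj_l)=\rho\,\partial_tA_k+2j_l\partial_lA_k .$$
The product rules used here follow by mollifying the potentials, given the integrability listed above. Adding the last two identities, we obtain the momentum equation in (H3) with the extra term $\rho F_{0k}+2j_lF_{lk}$ on the right. This term vanishes by \eqref{eq}.
\end{proof}

From now on we assume only (H1)--(H3), with $M\ge1$. We use the following standard facts for compactly supported $f\in W^{1,4/3}(\R^2)$ and $y\in\R^2$:
\begin{gather}
\iint\frac{\nabla f(x)\cdot\nabla f(x')}{|x-x'|}\,dx\,dx'=2\pi[f]^2\le C\|\nabla f\|_{4/3}^2,\label{F1}\\
\|f\|_2^2\le C\|f\|_1^{2/3}[f]^{4/3},\label{F2}\\
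[f]^2=c\iint\frac{|f(x)-f(x')|^2}{|x-x'|^3}\,dx\,dx',\qquad \int\frac{|f(x)|^2}{|x-y|}\,dx\le C[f]^2 .\label{F3}
\end{gather}
Here \eqref{F1} combines Plancherel's theorem with the Hardy--Littlewood--Sobolev inequality, and \eqref{F2} follows by splitting frequencies. For \eqref{F3} see \cite[Ch.~V]{St} and \cite{He}. From \eqref{F3} we deduce that, for $\omega\in C^1(\R^2)$,
\begin{equation}\label{mult}
[\omega f]\le C[f]\,\sup_x\big(|\omega(x)|+|x-y||\nabla\omega(x)|\big).
\end{equation}
Indeed, if the supremum is $1$, then $|\omega(x)-\omega(x')|\le4\min\{1,|x-x'|/|x-y|\}$, and so $\int|\omega(x)-\omega(x')|^2|x-x'|^{-3}dx'\le C/|x-y|$.

By (L), $\cL$ is convolution with a real even distribution $\Gamma$, which is homogeneous of degree $-2$ and smooth away from the origin. Let $S_{kl}$ be convolution with $z_l\partial_k\Gamma(z)$. Its symbol is $-\partial_{\xi_l}(\xi_k\ell)$, which again satisfies (L), and $S_{kk}=-2\cL$. These operators are bounded on $L^q$ for $1<q<\infty$. In particular
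$$\|\rho\nabla\cL\rho\|_1\le C\|\rho\|_4\|\nabla\rho\|_{4/3}\le CM^{1/2}\|\theta\|_1^{3/2}.$$
So all the densities in (H3) belong to $L^\infty_{\rm loc}(I;L^1)$.

\begin{lemma}\label{lem:one}
Let $a\in C_c^4(\R^2)$ and $H=\mathrm{Id}-\nabla^2a$. Then, in $\mathcal D'(I)$,
$$\frac{d^2}{dt^2}\int a\rho\le4E(t)-4\int H_{kl}T_{kl}-\int\rho H_{kl}S_{kl}\rho+CM^2\|\nabla^4a\|_\infty .$$
\end{lemma}

\begin{proof}
By (H3),
$$\frac{d^2}{dt^2}\int a\rho=4\int\partial_k\partial_la\,T_{kl}-\int\rho\,\Delta^2a+2\int\rho\nabla a\cdot\nabla\cL\rho .$$
Since $S_{kk}=-2\cL$, it suffices to show that, for $Y=\nabla a$,
\begin{equation}\label{comm}
\Big|2\int\rho\,Y\cdot\nabla\cL\rho-\int\rho\,\partial_lY_k\,S_{kl}\rho\Big|\le C\|\nabla^3Y\|_\infty\|\rho\|_1^2 .
\end{equation}
By approximation of $\rho$ in $L^1\cap W^{1,4/3}$ and of $Y$ in $C^3$, we may take both in $C_c^\infty$. The distribution $\partial_k\Gamma$ is odd and $z_l\partial_k\Gamma$ is even. Hence the difference in \eqref{comm} equals $\langle\partial_k\Gamma,\Psi_k\rangle$, where
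$$\Psi(z)=\int\Big(Y(y+z)-Y(y)-\frac{z_l}2\big(\partial_lY(y+z)+\partial_lY(y)\big)\Big)\rho(y+z)\rho(y)\,dy .$$
By the trapezoid rule, the large bracket is at most $C\|\nabla^3Y\|_\infty|z|^3$ in modulus. Thus $\Psi$ vanishes to third order at the origin. As $\partial_k\Gamma$ is homogeneous of degree $-3$, the pairing is an absolutely convergent integral against a kernel bounded by $C|z|^{-3}$. This proves \eqref{comm}.
\end{proof}

The next lemma takes the place of a dispersive estimate. The coefficient of $[\tilde f]^2$ in it involves only the local mass.

\begin{lemma}\label{lem:two}
Let $B=B(z,r)$ with $r\le1$, and let $2B=B(z,2r)$. Let $\chi\in C_c^\infty(B)$ and $\tilde\chi\in C_c^\infty(\R^2)$ take values in $[0,1]$, with $|\nabla^i\chi|\le Cr^{-i}$ for $i\le3$ and $\tilde\chi=1$ on $2B$. Put
$$f=\chi\rho,\quad \tilde f=\tilde\chi\rho,\quad m=\int_B\rho,\quad K=\int_B\theta+\frac m{r^2},\quad Q(t)=\iint|x-y|f(x)f(y)\,dx\,dy .$$
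Then $[f]^2\le Cm^{1/2}K^{3/2}$ for a.e.\ $t$, and, in $\mathcal D'(I)$,
\begin{equation}\label{Qineq}
Q''\ge4\pi[f]^2-Cm[\tilde f]^2-\frac{CM}r\int_B\theta-\frac{CM^2m}{r^3}.
\end{equation}
\end{lemma}

\begin{proof}
The Gagliardo--Nirenberg inequality for $\sqrt\rho$ on $B$ and (H2) give $\|\rho\|_{L^2(B)}^2\le CmK$. By H\"older's inequality,
\begin{equation}\label{GN}
\|\rho\|_{L^{4/3}(B)}\le Cm^{3/4}K^{1/4},\qquad \big\||\nabla\rho|+r^{-1}\rho\big\|_{L^{4/3}(B)}\le Cm^{1/4}K^{3/4}.
\end{equation}
With \eqref{F1}, this proves the first assertion.

For $0<\tau<r$ let $h(x)=(|x|^2+\tau^2)^{1/2}$. This function is convex, with $|\nabla h|\le1$ and $|\nabla^2h|\le C/|x|$. Also $h(x-y)\le3r$ on $B\times B$. Set
$$\Phi(x,y)=\chi(x)\chi(y)h(x-y),\qquad U=h*f,\qquad Q_\tau=\iint\Phi(x,y)\rho(x)\rho(y).$$
We approximate $\Phi$ in $C^4$ by finite sums of products of test functions of $x$ and of $y$. Then (H3) and the product rule give $Q_\tau''=8I_1+2I_2+4I_3$, where
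\begin{gather*}
I_1=\iint\Big(\partial_{x_k}\partial_{x_l}\Phi\;T_{kl}(x)\rho(y)+\partial_{x_k}\partial_{y_l}\Phi\;j_k(x)j_l(y)\Big),\\
I_2=\int\nabla\rho\cdot\nabla\Delta(\chi U),\qquad I_3=\int\rho\,\nabla(\chi U)\cdot\nabla\cL\rho .
\end{gather*}

\emph{The term $I_1$.} Let $X(x,y)=\sqrt{\rho(y)}\,u(x)-\sqrt{\rho(x)}\,u(y)$. By (H2) and symmetry in $x$ and $y$, the part of $I_1$ in which both derivatives fall on $h$ is at least
$$\frac12\iint\chi(x)\chi(y)\,\partial_k\partial_lh(x-y)\,X_kX_l\ge0 .$$
The remaining coefficients are supported in $B\times B$ and bounded by $C/r$. Since $|T_{kl}|\le\theta$ and $(\int_B|j|)^2\le m\int_B\theta$, we get
\begin{equation}\label{I1}
I_1\ge-Cr^{-1}mK .
\end{equation}

\emph{The term $I_2$.} Expanding $\Delta(\chi U)$ and integrating by parts once, we have
$$I_2=\int\nabla f\cdot\nabla\Delta U+\int(2\nabla\rho\cdot\nabla\chi+\rho\Delta\chi)\Delta U+\int\nabla\rho\cdot\nabla(2\nabla\chi\cdot\nabla U+U\Delta\chi).$$
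Let $W=|x|^{-1}*f$. On $B$ we have $|\nabla^2U|+r^{-1}|\nabla U|+r^{-2}|U|\le CW$, and $\|W\|_4\le C\|f\|_{4/3}$. By \eqref{GN}, the last two integrals are bounded in modulus by
$$Cr^{-1}\int_B\big(|\nabla\rho|+r^{-1}\rho\big)W\le Cr^{-1}mK .$$
Hence
\begin{equation}\label{I2}
I_2\ge\iint\Delta h(x-y)\,\nabla f(x)\cdot\nabla f(y)-Cr^{-1}mK .
\end{equation}

\emph{The term $I_3$.} Write $\cL\rho=\cL\tilde f+\cL(\rho-\tilde f)$. Since $\rho-\tilde f$ vanishes on $2B$, we have $|\nabla\cL(\rho-\tilde f)|\le CMr^{-3}$ on $B$. Also $|\nabla(\chi U)|\le Cm$. So the second piece contributes at most $CMm^2r^{-3}$. The first piece contributes
$$\int f(y)\Big(\int f(x)\nabla h(x-y)\cdot\nabla\cL\tilde f(x)\,dx\Big)dy+\int\tilde f\,U\nabla\chi\cdot\nabla\cL\tilde f .$$
By Plancherel's theorem, $|\int v\cdot\nabla\cL\tilde f|\le C[v][\tilde f]$ for compactly supported $v\in W^{1,4/3}$. Applying \eqref{mult} with centre $y$, and then twice with centre $z$, we find
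$$[f\nabla h(\cdot-y)]\le C[f],\qquad [f]=[\chi\tilde f]\le C[\tilde f],\qquad [\tilde f\,U\nabla\chi]\le Cm[\tilde f].$$
Therefore
\begin{equation}\label{I3}
|I_3|\le Cm[\tilde f]^2+CMm^2r^{-3}.
\end{equation}

Now let $\tau\to0$. Then $Q_\tau\to Q$ uniformly, and $\Delta h\to|x|^{-1}$ with $0\le\Delta h\le2|x|^{-1}$. The double integral in \eqref{I2} tends to $2\pi[f]^2$ for a.e.\ $t$. It is bounded by $Cm^{1/2}K^{3/2}\in L^\infty_{\rm loc}(I)$. Since $1\le M$ and $m\le M$, \eqref{Qineq} follows from \eqref{I1}--\eqref{I3}.
\end{proof}

We now define the weights. Fix a nondecreasing $q\in C^4([0,\infty))$ with $q=0$ on $[0,1]$, $q(s)=(s-1)^5$ on $[1,\frac32]$, and $q=1$ on $[2,\infty)$. Put
$$b=\int_0^\infty s(1-q(s))\,ds\in[\tfrac12,2],\qquad \zeta(x)=\frac1b\int_{|x|}^\infty s(1-q(s))\,ds .$$
Then $0\le\zeta\le1$, $\zeta=0$ for $|x|\ge2$, and
\begin{equation}\label{zeta}
1-\zeta(x)\le|x|^2\ \text{ for all }x,\qquad 1-\zeta(x)\ge\tfrac1{16}\ \text{ for }|x|\ge\tfrac12 .
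\end{equation}
The eigenvalues of $\mathrm{Id}+b\nabla^2\zeta(x)$ are $q(|x|)$ and $q(|x|)+|x|q'(|x|)$. Thus, with $s=(|x|-1)_+$,
\begin{equation}\label{eig}
cs^5\,\mathrm{Id}\le\mathrm{Id}+b\nabla^2\zeta(x)\le Cs^4\,\mathrm{Id}\qquad\text{for }|x|\le2 .
\end{equation}

Let $\eta\in(0,1]$ be a constant depending only on $\ell$, to be fixed in Proposition \ref{prop}. Set
$$N=\lceil M/\eta\rceil,\qquad \Lambda=6\sqrt{M/\eta},\qquad R_n=\Lambda^n .$$
A \emph{well} is a pair $w=(z,n)$, where $z\in\R^2$ and the \emph{level} $n$ is a nonnegative integer. We attach to it the function $\zeta_w(x)=\zeta((x-z)/R_n)$, the open disc $O_w=B(z,2R_n)$ and the \emph{core} $\overline{B(z,R_n)}$. A \emph{configuration} $\sigma$ is a finite, possibly empty, set of wells of levels at most $N$ whose discs $O_w$ are pairwise disjoint. Define
$$G_\sigma(\rho)=\sum_{w=(z,n)\in\sigma}R_n^2\Big(\int\zeta_w\rho-(n+1)\eta\Big),\qquad G(\rho)=\sup_\sigma G_\sigma(\rho).$$
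If $\rho\ge0$ and $\|\rho\|_1\le M$, then $0\le G(\rho)\le R_N^2M$.

\begin{lemma}\label{lem:select}
Let $\rho\ge0$, $\|\rho\|_1\le M$ and $G_\sigma(\rho)\ge G(\rho)-\eta$. If $x$ lies in no core of $\sigma$, then
$$\int_{B(x,1/2)}\rho\le80\eta .$$
\end{lemma}

\begin{proof}
We make two comparisons. First, removing a well from $\sigma$ raises $G_\sigma$ by at most $\eta$. Since $R_n\ge1$, this gives
\begin{equation}\label{remove}
\int\zeta_w\rho\ge n\eta\qquad\text{for every }w=(z,n)\in\sigma .
\end{equation}
Second, let $0\le i\le N+1$, and suppose that $O_{(x,i)}$ meets no disc of $\sigma$ of level $i$ or higher. We claim that
\begin{equation}\label{insert}
\int\zeta_{(x,i)}\rho\le(i+3)\eta .
\end{equation}
For $i=N+1$ this holds because $M\le N\eta$. For $i\le N$, insert $(x,i)$ into $\sigma$ and delete the wells whose discs meet $O_{(x,i)}$. The deleted wells have levels below $i$ and disjoint discs. Together they contribute at most $\Lambda^{-2}R_i^2M\le R_i^2\eta$ to $G_\sigma$. Hence
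$$R_i^2\Big(\int\zeta_{(x,i)}\rho-(i+1)\eta\Big)\le\eta+R_i^2\eta,$$
which proves \eqref{insert}.

Call $(z,n)\in\sigma$ \emph{near} if $|x-z|<4R_n$. If $O_{(x,i)}$ meets the disc of a well of level at least $i$, then that well is near. So if no well is near, \eqref{insert} holds with $i=0$. As $\zeta_{(x,0)}\ge\frac34$ on $B(x,\frac12)$, the lemma follows in this case.

Otherwise let $w=(z,n)$ be a near well of highest level. Then \eqref{insert} holds with $i=n+1$. The disc $B'=B(x,6R_n)$ contains $O_w$ and $B(x,\frac12)$. By \eqref{zeta}, $\zeta_{(x,n+1)}\ge1-36\Lambda^{-2}$ on $B'$. Therefore
$$\int_{B'}\rho\le(n+4)\eta+36\Lambda^{-2}M=(n+5)\eta .$$
Subtracting \eqref{remove}, we get $\int_{B'}(1-\zeta_w)\rho\le5\eta$. Since $|x-z|>R_n\ge1$, \eqref{zeta} gives $1-\zeta_w\ge\frac1{16}$ on $B(x,\frac12)$. The lemma follows.
\end{proof}

For a configuration $\sigma$ put
$$a_\sigma=-b\sum_{w=(z,n)\in\sigma}R_n^2\zeta_w,\qquad H=\mathrm{Id}-\nabla^2a_\sigma .$$
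Then $-bG_\sigma(\rho)$ and $\int a_\sigma\rho$ differ by a constant independent of $\rho$. Let $\delta(x)$ be the minimum of $1$ and the distance from $x$ to the union of the cores, with $\delta\equiv1$ if $\sigma$ is empty. We have
\begin{equation}\label{H}
cR_N^{-5}\delta^5\,\mathrm{Id}\le H\le C\delta^4\,\mathrm{Id},\qquad \|\nabla^4a_\sigma\|_\infty\le C .
\end{equation}
Indeed, outside the discs $O_w$ we have $H=\mathrm{Id}$ and $\delta=1$. If $x\in O_{(z,n)}$, then all other cores are at distance at least $1$ from $x$. Hence $s=(|x-z|/R_n-1)_+$ satisfies $s\le\delta(x)\le R_Ns$, and \eqref{eig} applies.

For each $\sigma$ we fix a Whitney partition of $\Omega=\{\delta>0\}$, as in \cite[Ch.~VI]{St}. Take a maximal family of points $z_\nu\in\Omega$ such that the discs $B(z_\nu,\delta(z_\nu)/100)$ are disjoint. Put $r_\nu=\delta(z_\nu)/20$ and $B_\nu=B(z_\nu,r_\nu)$. Write $\mu\sim\nu$ if $2B_\mu$ meets $2B_\nu$. Since $\delta$ is $1$-Lipschitz, the discs $B(z_\nu,r_\nu/2)$ cover $\Omega$, and the following hold with absolute constants.
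\begin{itemize}
\item[(i)] $18r_\nu\le\delta\le22r_\nu$ on $2B_\nu$. In particular $r_\mu\le2r_\nu$ when $\mu\sim\nu$.
\item[(ii)] For each $\nu$ there are at most $C$ indices $\mu\sim\nu$.
\item[(iii)] There are $0\le\chi_\nu\in C_c^\infty(B_\nu)$ with $\sum_\nu\chi_\nu=1$ on $\Omega$ and $|\nabla^i\chi_\nu|\le Cr_\nu^{-i}$ for $i\le3$.
\end{itemize}
The function $\tilde\chi_\nu=\sum_{\mu\sim\nu}\chi_\mu$ equals $1$ on $2B_\nu$. Put $f_\nu=\chi_\nu\rho$, $\tilde f_\nu=\tilde\chi_\nu\rho$, $m_\nu=\int_{B_\nu}\rho$, and
$$Q_\sigma(\rho)=\sum_\nu r_\nu^6\iint|x-y|f_\nu(x)f_\nu(y)\,dx\,dy .$$
Since $r_\nu\le\frac1{20}$ and $\sum_\nu\chi_\nu\le1$, nonnegative densities $\rho,\rho'$ of mass at most $M$ satisfy
\begin{equation}\label{Qbound}
0\le Q_\sigma(\rho)\le M^2,\qquad |Q_\sigma(\rho)-Q_\sigma(\rho')|\le M\|\rho-\rho'\|_1 .
\end{equation}
The corrected variance is
$$V_\sigma(\rho)=-bG_\sigma(\rho)-\varepsilon Q_\sigma(\rho),\qquad \varepsilon=c_0R_N^{-5}M^{-2}.$$

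\begin{proposition}\label{prop}
There are $\eta\in(0,1]$ and $c_0\in(0,\eta/4]$, depending only on $\ell$, with the following property. Let $\sigma$ be a configuration and $J\subset I$ an open interval such that $G_\sigma(\rho(t))\ge G(\rho(t))-\eta$ for all $t\in J$. Then, in $\mathcal D'(J)$,
$$\frac{d^2}{dt^2}V_\sigma(\rho(t))\le4E(t)+C_1,\qquad\text{where } C_1=CM^2\varepsilon^{-2}.$$
\end{proposition}

\begin{proof}
Let $Z(t)=\sum_\nu r_\nu^6[f_\nu]^2$. By the first assertion of Lemma \ref{lem:two} and by (ii),
$$Z\le CM^{1/2}\sum_\nu\Big(\int_{B_\nu}(\theta+\rho)\Big)^{3/2}\le CM^{1/2}\big(\|\theta\|_1+M\big)^{3/2}.$$
Thus $Z\in L^\infty_{\rm loc}(I)$. By (i) and (ii),
\begin{equation}\label{neigh}
\sum_\nu r_\nu^6[\tilde f_\nu]^2\le CZ,\qquad \sum_\nu r_\nu^4\|\tilde f_\nu\|_2^2\le C\sum_\nu r_\nu^4\|f_\nu\|_2^2 .
\end{equation}

Lemma \ref{lem:select} gives $m_\nu(t)\le80\eta$ for all $\nu$ and all $t\in J$. We multiply \eqref{Qineq} for $B_\nu$ by $r_\nu^6$ and sum over $\nu$. Each of the resulting series has terms of one sign and a locally bounded sum, so it converges in $\mathcal D'(J)$. We obtain
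$$\frac{d^2}{dt^2}Q_\sigma\ge(4\pi-C\eta)Z-CM\int\delta^5\theta-CM^3 .$$
The constants $C$ here do not depend on $\eta$, $M$ or $\sigma$. We fix $\eta$ so that $4\pi-C\eta\ge1$. Then
\begin{equation}\label{Qsum}
\frac{d^2}{dt^2}Q_\sigma\ge Z-CM\int\delta^5\theta-CM^3 .
\end{equation}

Next we apply Lemma \ref{lem:one} to $a_\sigma$. On $B_\nu$ we have $|H|\le Cr_\nu^4$ by \eqref{H}, and $|S_{kl}(\rho-\tilde f_\nu)|\le CMr_\nu^{-2}$. Outside $\Omega$ we have $H=0$. Using \eqref{neigh}, \eqref{F2} and H\"older's inequality for sums, we find
\begin{align*}
\Big|\int\rho H_{kl}S_{kl}\rho\Big|&\le C\sum_\nu r_\nu^4\Big(\|f_\nu\|_2\|\tilde f_\nu\|_2+Mr_\nu^{-2}\|f_\nu\|_1\Big)\\
&\le C\sum_\nu\big(r_\nu^6[f_\nu]^2\big)^{2/3}\|f_\nu\|_1^{2/3}+CM^2\\
&\le CM^{2/3}Z^{2/3}+CM^2 .
\end{align*}
Since $T\ge0$, \eqref{H} also gives $H_{kl}T_{kl}\ge cR_N^{-5}\delta^5\theta$. Hence
\begin{equation}\label{Gsum}
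-b\frac{d^2}{dt^2}G_\sigma\le4E(t)-cR_N^{-5}\int\delta^5\theta+CM^{2/3}Z^{2/3}+CM^2 .
\end{equation}
From \eqref{Qsum}, \eqref{Gsum} and $\varepsilon M^3\le M$ we get
$$\frac{d^2}{dt^2}V_\sigma\le4E(t)-\big(cR_N^{-5}-C\varepsilon M\big)\int\delta^5\theta+\big(CM^{2/3}Z^{2/3}-\varepsilon Z\big)+CM^2 .$$
We choose $c_0\le\eta/4$ so small that the first bracket is nonnegative. By Young's inequality, the second bracket is at most $CM^2\varepsilon^{-2}$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:hydro}]
For $\lambda>0$, the triple $(\lambda^2\rho,\lambda^3j,\lambda^4T)(\lambda^2t,\lambda x)$ satisfies (H1)--(H3) on $\lambda^{-2}I$ with the same $M$, and its energy is at most $-\lambda^2e$. This scaling leaves $e|I|$ unchanged. We may therefore assume that $4e=C_1+1$, where $C_1$ is the constant of Proposition \ref{prop}.

Write $V_\sigma(t)=V_\sigma(\rho(t))$ and define
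$$V(t)=\inf_\sigma V_\sigma(t).$$
By \eqref{Qbound} and $\varepsilon M^2\le\eta/4$,
\begin{equation}\label{Vbound}
-2R_N^2M-1\le V(t)\le-bG(\rho(t))\le0 .
\end{equation}
If $V_\sigma(t)\le V(t)+\eta/4$, then \eqref{Qbound} and \eqref{Vbound} give $bG(\rho(t))-bG_\sigma(\rho(t))\le\eta/2$. Since $b\ge\frac12$, we conclude that
\begin{equation}\label{near}
V_\sigma(t)\le V(t)+\frac\eta4\quad\Longrightarrow\quad G_\sigma(\rho(t))\ge G(\rho(t))-\eta .
\end{equation}

We claim that $V(t)+t^2/2$ is concave on $I$. For every $\sigma$,
$$|V_\sigma(t)-V_\sigma(s)|\le(2R_N^2+\varepsilon M)\|\rho(t)-\rho(s)\|_1,$$
and the same bound holds for $V$. By (H1), each point of $I$ lies in an open interval $J$ on which $V$ and all the $V_\sigma$ have oscillation at most $\eta/16$. Let $\Sigma$ be the set of those $\sigma$ for which $V_\sigma(s)\le V(s)+\eta/8$ at some $s\in J$. Then $V=\inf_{\sigma\in\Sigma}V_\sigma$ on $J$.

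Each $\sigma\in\Sigma$ satisfies $V_\sigma\le V+\eta/4$ on all of $J$. By \eqref{near} and Proposition \ref{prop},
$$V_\sigma''\le-4e+C_1=-1\quad\text{in }\mathcal D'(J).$$
So the continuous function $V_\sigma+t^2/2$ is concave on $J$. An infimum of concave functions is concave, hence $V+t^2/2$ is concave on $J$. Concavity on an interval is a local property, and the claim follows.

For $t_1<t_2$ in $I$, the claim and \eqref{Vbound} give
$$\frac{(t_2-t_1)^2}8\le V\Big(\frac{t_1+t_2}2\Big)-\frac{V(t_1)+V(t_2)}2\le2R_N^2M+1 .$$
Thus $|I|\le CR_NM^{1/2}$. Since $e=(C_1+1)/4\le CR_N^{10}M^6$, we have $e|I|\le CR_N^{11}M^7$. Finally, $R_N=(36M/\eta)^{\lceil M/\eta\rceil/2}$ and $\eta$ depends only on $\ell$. This proves \eqref{life}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor}]
Theorem \ref{thm:main} follows from Lemma \ref{lem:cons} and Theorem \ref{thm:hydro}. In the corollary, mass and energy are conserved. So Theorem \ref{thm:main} applies on $(-T_-,T_+)$ with $e=|E[\phi_0]|$ and $M=\max\{1,\|\phi_0\|_2^2\}$, and both endpoints are finite. If $\|\nabla\phi(t)\|_2$ stayed bounded along a sequence tending to an endpoint, the local theory would extend the solution beyond that endpoint. This contradicts maximality.
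\end{proof}

\end{document}
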